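# Airy universality at edges of rough and disordered log-gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one-dimensional log-gases, at any inverse temperature $\beta>0$, whose Hamiltonian is perturbed on the scale of the particle spacing by short-range forces, hard cores, measurable potentials or quenched disorder. We prove that the extreme particles still converge to the Airy$_\beta$ process. The hypotheses concern only the law of one particle given the others. They allow perturbations of size $N^{1/3-\varepsilon}$ per particle, and the exponent $1/3$ is optimal. When stationary disorder survives the edge scaling, we construct a new limit that depends only on $\beta$ and the rescaled disorder. The proof combines a monotone comparison with a rigidity estimate, derived from the maximum principle, that loses no factor of $N$ near the edge. It also characterizes the Airy$_\beta$ process by its conditional laws.

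## 1. Introduction

The $\beta$-ensemble, or log-gas, is the probability measure on $\mathbb R^N$ proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i e^{-\beta NV(\lambda_i)}\,d\lambda_i. \tag{1.1}$$
For $\beta=1,2,4$ it describes the eigenvalues of an invariant random matrix. Its empirical measure converges to an equilibrium measure $\mu$, whose density typically vanishes like a square root at the right endpoint $b$ of the support. Neighboring particles are at distance of order $1/N$ in the bulk and $N^{-2/3}$ near $b$. For quadratic $V$, the rescaled extreme particles converge to the Airy$_\beta$ process, whose first point defines the Tracy–Widom$_\beta$ law [RRV11].

### Edge universality and microscopic perturbations

The Airy$_\beta$ limit does not depend on $V$. This was proved for the classical $\beta$ and polynomial $V$ in [DG07], for $\beta\ge1$ and regular $V\in C^4$ in [BEY14], and for all $\beta>0$ with convex polynomial or sufficiently smooth $V$ in [KRV16, BFG15]. The optimal local law for analytic $V$ is in [BMP22]. Smooth additional interactions of macroscopic range are treated in [FG16, KV18].

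Much less is known when the gas is modified at the scale $1/N$, for instance by giving the particles a hard core or by placing them in a disordered medium. Such a modification changes probabilities by factors exponential in $N$, and there is no reason for it to preserve the bulk statistics. Loop equations and transport maps differentiate the Hamiltonian, and here the additional force is either undefined or as large as the confining force.

For $\beta=2$ and one-body perturbations the gas remains determinantal. Christoffel functions then give access to non-smooth weights [Lub09, LL11], and particular deformations at the edge have been solved by Riemann–Hilbert methods [IKO08, GS23]. For general $\beta$, the closest result is [GH19]. It proves edge universality for discrete $\beta$-ensembles with $\beta\ge1$, using Nekrasov's equations, which depend on the special form of the interaction.

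The question is whether Tracy–Widom statistics are stable under general microscopic perturbations. To our knowledge it was open for every $\beta$ in the case of short-range interactions, and for $\beta\neq2$ in the case of rough potentials. We answer it as follows.

**Theorem 1.1.** *Let $\beta>0$, and let $V$ have a regular right edge (Assumption 2.1). The largest particles converge to the Airy$_\beta$ process, with unchanged centering and scaling, after any one of the following is added to the Hamiltonian of (1.1):*

1. *a bounded nonnegative pair potential $w(N(\lambda_i-\lambda_j))$ with $w$ compactly supported, or a hard core of diameter $a/N$ with $2a\|d\mu/d\lambda\|_\infty<1$;*
2. *a quenched potential $W(N\lambda)$, where $W$ is a continuous stationary ergodic process with $\mathbb Ee^{|W(0)|}<\infty$ (convergence is then in probability with respect to $W$);*
3. *a measurable potential, bounded by $N^{1/3-\varepsilon}$, that vanishes in a fixed neighborhood of $b$;*
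4. *a symmetric function of all the particles that is $N^{1/3-\varepsilon}$-Lipschitz in each variable.*

*The last statement is false for $\varepsilon=0$.*

These are cases of a single criterion, Theorem 2.5. The criterion also locates the point at which disorder destroys the Airy$_\beta$ limit, and identifies the limit there (Theorem 2.9). For example, a fractional Brownian potential of index $H<1/2$ is invisible at the edge if its amplitude is $o(N^{2H/3})$, and produces a different process if its amplitude is a constant multiple of $N^{2H/3}$.

### Proof ideas

We measure the distance $s$ from the edge in units of $N^{-2/3}$. The first step shows that the counting function is within $O(s^{\theta})$ of its equilibrium value, for some $\theta<1/2$ and with a constant that is tight in $N$. We never differentiate the Hamiltonian. Instead we remove one particle and reinsert it where the logarithmic potential of the others, minus a barrier of size $s^\theta$, is largest. This shows that no particle sits where the potential is low, and the maximum principle then bounds the potential from both sides. A positive barrier in the slit plane exists precisely when $\theta<1/2$, which accounts for the threshold $N^{1/3}$.

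Comparing a configuration with its one-particle relocations is classical for Fekete points [ST97], and was used at positive temperature in [Ame18, Tho24]. Deducing discrepancy bounds from potential bounds is also classical [Tot93]. What we add is the barrier, together with a count of relocations that avoids a union bound over $N$ particles.

The spacing at distance $s$ is $s^{-1/2}$. Rigidity therefore puts the $k$-th particle within $o(1)$ of its classical location as $k\to\infty$, and monotonicity carries this small error to the first particles. This combination of rigidity and monotone comparison was used for lozenge tilings at smooth edges in [AH21] and at cusps in [HYZ23, Lemma 3.1 and Section 4]. It relies on translation invariance, which disorder breaks. We recover that invariance by averaging over the disorder, a standard device for interfaces in random media (see, e.g., [DEHP24]).

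The resulting uniqueness theorem is a fixed-time, general $\beta$ counterpart of the characterization of the Airy line ensemble in [AH23]. Gibbs descriptions of related processes appear in [Buf20, DHLM21].

Several questions remain. We do not treat local statistics in the bulk, disorder stronger than critical, or uniqueness of the limit in a non-stationary limiting environment.

### Organization of the remaining text

Section 2 contains the definitions and precise statements. Section 3 develops the monotonicity and Gibbs properties of the limiting system. Section 4 proves universality, assuming one lemma on limit points. Rigidity is proved in Section 5, and that lemma in Section 6. Section 7 treats the concrete models.

## 2. Setup and main results

We fix $\beta>0$ and take $N$ large. The letters $c,C$ denote positive constants that are independent of $N$. We write $\langle z\rangle=2+|z|$ and $s_\pm=\max(\pm s,0)$, and set
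$$\gamma_k=(3\pi k/2)^{2/3},\qquad\text{so that}\qquad \int_0^{\gamma_k}\frac{\sqrt s}{\pi}\,ds=k.$$
Locally finite measures on $\mathbb R$ carry the vague topology, and sequences carry the product topology. All statements about $N\to\infty$ also hold along subsequences.

### 2.1. Equilibrium measure and edge coordinates

Let $\mu$ be the probability measure minimizing $-\iint\log|\lambda-t|\,d\mu\, d\mu+2\int Vd\mu$, and let $b=\max\operatorname{supp}\mu$. Put
$$\zeta(\lambda)=V(\lambda)-\int\log|\lambda-t|\,\mu(dt)-\text{const}.$$
Under the assumption below, the constant can be chosen so that $\zeta\ge0$, with equality on $\operatorname{supp}\mu$ [ST97].

**Assumption 2.1.** The function $V$ is locally Lipschitz, and $\liminf_{|\lambda|\to\infty}V(\lambda)/|\lambda|>0$. The measure $\mu$ has a bounded density $\varrho$. We have $\zeta>0$ on $(b,\infty)$, and for some $\kappa>0$, as $t\downarrow0$,
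$$\varrho(b-t)=(1+o(1))\frac{\kappa^{3/2}}{\pi}\sqrt t,\qquad \zeta(b+t)=(1+o(1))\frac23(\kappa t)^{3/2}.$$

This is the usual regular soft edge. It holds for every uniformly convex real-analytic $V$. For $V=\lambda^2/4$ we have $b=2$ and $\kappa=1$.

We work in the coordinate $s=\kappa N^{2/3}(b-\lambda)$, so that the largest particle becomes the leftmost one. Let $\mu_N$ be the image of $N\mu$, let $\varrho_N$ be its density, and let $\zeta_N(s)=N\zeta(\lambda)$. Take $S$ to be a small multiple of $N^{2/3}$, and $C_0$ a large constant. Assumption 2.1 gives
$$\varrho_N(s)\le C\sqrt{s_+},\qquad \varrho_N(s)\ge c\sqrt s\ \text{ on }[0,S],\qquad \operatorname{supp}\mu_N\subset[0,C_0S], \tag{2.1}$$
$$\zeta_N(s)\ge c|s|\quad\text{for }s\notin[-1,C_0S], \tag{2.2}$$
$$\varrho_N(s)\to\sqrt{s_+}/\pi,\qquad \zeta_N(s)\to\tfrac23s_-^{3/2}\qquad\text{locally uniformly.} \tag{2.3}$$
For a finite set $\omega\subset\mathbb R$ define
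$$u_\omega(z)=\sum_{a\in\omega}\log|z-a|-\int\log|z-s|\,\mu_N(ds),\qquad z\in\mathbb C.$$

### 2.2. Environments

Let $X=\{x_1<\dots<x_N\}$ be any random set of $N$ points, and write $\omega_k=X\setminus\{x_k\}$. Remove a uniformly chosen point, and let $K_\omega$ be its conditional law given the remaining set $\omega$. Thus, for $G\ge0$,
$$\mathbb E\sum_kG(\omega_k,x_k)=\mathbb E\sum_k\int G(\omega_k,s)\,K_{\omega_k}(ds). \tag{2.4}$$
An *environment* for $X$ is a measurable family of locally finite measures $\nu_\omega$ such that
$$K_\omega(ds)=Z_\omega^{-1}e^{\beta(u_\omega(s)-\zeta_N(s))}\,\nu_\omega(ds). \tag{2.5}$$
For (1.1) one may take Lebesgue measure. If $d\lambda_i$ is replaced by another measure, one may take any multiple of its image in the edge coordinate. Additional interactions make $\nu_\omega$ depend on $\omega$.

Fix $\theta\in(0,1/2)$ and $\eta\in(0,1]$.

**Definition 2.2.** A point $y\in\operatorname{supp}\mu_N$ is *vacant* for $\omega$ if
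$$\sum_{a\in\omega}\log_+\frac r{|a-y|}\le(1+\eta)\int\log_+\frac r{|s-y|}\,\mu_N(ds)\qquad\text{for all }r>0. \tag{2.6}$$

Taking $r=e\rho$ and using (2.1), we see that a vacant point satisfies
$$\#\{a\in\omega:|a-y|\le\rho\}\le C\rho\,(\langle y\rangle+\rho)^{1/2}. \tag{2.7}$$
In particular, for some $\delta\in(0,1)$ depending only on $V$,
$$\operatorname{dist}(y,\omega)\ge3\delta\langle y\rangle^{-1/2}. \tag{2.8}$$

**Definition 2.3.** For $A\ge1$, the set $\omega$ is *$A$-regular* if
$$\int e^{-A\langle s\rangle^\theta-\beta\zeta_N(s)/2}\,\nu_\omega(ds)\le1, \tag{2.9}$$
and every vacant point $y$ satisfies
$$\nu_\omega(J(y))\ge e^{-A\langle y\rangle^\theta},\qquad J(y)=\{s:|s-y|\le A\langle y\rangle^{\theta-1/2},\ \operatorname{dist}(s,\omega)\ge\langle y\rangle^{-A}\}. \tag{2.10}$$
Let $\mathcal E_A$ be the event that $\omega_1,\dots,\omega_N$ are all $A$-regular. A sequence of systems is *tame* if, for some fixed $\theta$ and $\eta$, we have $\lim_{A\to\infty}\liminf_N\mathbb P(\mathcal E_A)=1$.

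Roughly, the environment may reward a particle at $s$ by $\langle s\rangle^\theta$, and it must admit a new particle at a comparable cost wherever the gas is not overcrowded.

### 2.3. The Airy$_\beta$ process and Gibbs measures

By [RRV11, Theorem 1.1], for (1.1) with $V=\lambda^2/4$, the sequence $(x_k)_{k\ge1}$ converges in law to the increasing sequence of eigenvalues of the stochastic Airy operator $-\partial_t^2+t+2\beta^{-1/2}B'(t)$ on $\mathbb R_+$, with Dirichlet boundary condition. We denote this law by $\mathrm{Airy}_\beta$. Under it, $-x_1$ has the Tracy–Widom$_\beta$ distribution.

For a nondecreasing sequence $\omega=(y_j)_{j\ge1}$ with $y_j-\gamma_j$ bounded, define
$$P_\omega(t)=\lim_{n\to\infty}e^{2\sqrt{\gamma_n}\,t/\pi}\prod_{j\le n}\frac{|y_j-t|}{|y_j-\mathrm i|},\qquad t\in\mathbb R. \tag{2.11}$$
Convergence is checked in Lemma 3.1. Let $\Omega$ be the set of strictly increasing sequences with $x_k-\gamma_k\to0$, and put $x_0=-\infty$.

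**Definition 2.4.** A locally finite measure $\nu$ is *admissible* if its support is unbounded below and $\int_{-\infty}^0e^{-q|s|^{3/2}}\nu(ds)<\infty$ for some $q<2\beta/3$. A probability measure on $\Omega$ is *$\nu$-Gibbs* if, for every $k$, the conditional law of $x_k$ given $\omega_k=(x_j)_{j\ne k}$ is proportional to
$$\mathbf 1\{x_{k-1}<t<x_{k+1}\}\,P_{\omega_k}(t)^\beta\,\nu(dt).$$

A random measure $\nu$ is *stationary up to normalization* if, for every $a\in\mathbb R$, the measures $\nu(\cdot+a)$ and $\nu$ have the same law modulo positive constant factors.

### 2.4. Main results

**Theorem 2.5.** *Consider a tame sequence. Suppose that, for each fixed $k$, the measure $\nu_{\omega_k}$ converges in probability to one deterministic measure $\nu$ whose support is unbounded below. Then $\nu$ is admissible, the laws of $(x_k)_{k\ge1}$ are tight, and every limit point is $\nu$-Gibbs. If $\nu$ is a multiple of Lebesgue measure, then $(x_k)_{k\ge1}$ converges in law to $\mathrm{Airy}_\beta$.*

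The limit is identified by the following uniqueness theorem.

**Theorem 2.6.** *(i) Let $\nu$ be a random admissible measure that is stationary up to normalization. Almost surely there is at most one $\nu$-Gibbs measure. When it exists, it is a measurable function of $\nu$, which we denote by $\mathrm{Airy}^\nu_\beta$.*

*(ii) $\mathrm{Airy}_\beta$ is the unique Gibbs measure for Lebesgue measure. It is $\nu$-Gibbs only if $\nu$ is a multiple of Lebesgue measure.*

The main estimate concerns the discrepancy
$$D(s)=\#\{k:x_k\le s\}-\mu_N((-\infty,s]).$$

**Theorem 2.7.** *Let $\theta<\theta'<1/2$ and $A\ge1$. There is $C$ such that for all large $N$ and all $T\ge1$, with probability at least $\mathbb P(\mathcal E_A)-Ce^{-T}$,*
$$x_1\ge-CT\qquad\text{and}\qquad|D(s)|\le CT^2\langle s\rangle^{\theta'}\quad\text{for all }s\in\mathbb R.$$

#### 2.4.1. Deterministic perturbations

**Theorem 2.8.** *Multiply (1.1) by one of the following factors, and normalize.*

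*(a) $\prod_ie^{W_N(\lambda_i)}$, where $W_N$ is measurable and $|W_N(\lambda)|\le C(1+N^{2/3}|\lambda-b|)^\theta$ for some $\theta<1/2$. Then $(x_k)$ converges to $\mathrm{Airy}_\beta$ if and only if every limit point of $\exp\big(W_N(b-s/(\kappa N^{2/3}))\big)\,ds$ is a multiple of Lebesgue measure.*

*(b) $\prod_{i<j}\varphi(N(\lambda_i-\lambda_j))$. Here $\varphi\ge0$ is even, measurable and bounded, equals $1$ outside a compact set, and satisfies $\inf_{|t|>a}\varphi(t)>0$ for some $a\ge0$ with $2a\|\varrho\|_\infty<1$. In addition, either $\varphi\le1$ or $\varphi$ vanishes near $0$. Then $(x_k)$ converges to $\mathrm{Airy}_\beta$.*

*(c) $e^{-F_N(\lambda_1,\dots,\lambda_N)}$, where $F_N$ is symmetric and $N^{1/3-\varepsilon}$-Lipschitz in each variable. If $\varepsilon>0$, then $(x_k)$ converges to $\mathrm{Airy}_\beta$. For $\varepsilon=0$ this can fail under every deterministic centering.*

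In case (b), and for bounded $W_N$ in case (a), any $\theta>0$ may be used. Theorem 2.7 then bounds the discrepancy by $N^\varepsilon$ throughout the support, for every $\varepsilon>0$.

#### 2.4.2. Quenched disorder

Replace each $d\lambda_i$ in (1.1) by $M_N(d\lambda_i)$, where $M_N$ is a random measure, and normalize for each realization. Let $\mathbb Q_N$ be the law of $(x_k)$ given $M_N$.

**Theorem 2.9.** *In each case below, $\mathrm{Airy}_\beta^\nu$ exists almost surely, and the random law $\mathbb Q_N$ converges to it in distribution.*

*(a) $M_N=e^{W(\lambda/\ell_N)}d\lambda$, where $W$ is continuous, stationary and ergodic, $\mathbb Ee^{|W(0)|}<\infty$, and $\kappa N^{2/3}\ell_N\to L\in[0,\infty]$. Here $\nu$ is Lebesgue measure if $L\in\{0,\infty\}$, and $\nu=e^{W(-s/L)}ds$ otherwise.*

*(b) $M_N=e^{\sigma_NB_H(\lambda)}d\lambda$, where $B_H$ is fractional Brownian motion of index $H<1/2$, and $\sigma_N(\kappa N^{2/3})^{-H}\to g\in[0,\infty)$. Here $\nu=e^{gB_H(s)}ds$.*

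*(c) $M_N=M$, where the law of $M$ modulo constant factors is invariant under all invertible affine maps, and $\log\big(M([0,1])/M([0,2])\big)$ has all moments. Here $\nu=M$.*

By Theorem 2.6(ii), the limit is $\mathrm{Airy}_\beta$ exactly when $\nu$ is a multiple of Lebesgue measure. It is therefore a different process in (a) when $0<L<\infty$ and $W$ is nonconstant, and in (b) when $g>0$.

Case (c) includes the subcritical Gaussian multiplicative chaos of the log-correlated field on $\mathbb R$, whose masses have finite moments of some positive and negative orders [RV14]. That measure is singular, so the limiting quenched law of the extreme particle is singular too.

## 3. Monotonicity and Gibbs properties

Direct integration gives, for $L\ge2|t|$,
$$\frac d{dt}\left[\int_0^L\log|t-s|\,\frac{\sqrt s}\pi\,ds+\frac23t_-^{3/2}\right]=-\frac2\pi\sqrt L+O\!\left(\frac{|t|}{\sqrt L}\right). \tag{3.1}$$
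The error equals $-\frac{2\sqrt{|t|}}\pi\arctan\sqrt{|t|/L}$ for $t<0$, and $\frac{\sqrt t}\pi\log\frac{\sqrt L+\sqrt t}{\sqrt L-\sqrt t}$ for $t>0$.

**Lemma 3.1.** *The limit (2.11) is locally uniform and vanishes exactly on $\omega$. Moreover:*

1. *As functions of $t$, we have $P_{\omega+a}(t+a)\propto P_\omega(t)$ and $P_{\omega\cup\{a\}}(t)\propto|t-a|P_\omega(t)$.*
2. *If $\omega\le\omega'$ coordinatewise, then $P_{\omega'}/P_\omega$ is nondecreasing on $(-\infty,\min\omega)$.*
3. *$\log P_\omega(t)=-\frac23|t|^{3/2}+O(|t|)$ as $t\to-\infty$.*

*Proof.* For bounded $t$ and large $j$, the logarithm of the $j$-th factor is $-t/\gamma_j+O(j^{-4/3})$. Comparison with an integral shows that $\sum_{j\le n}\gamma_j^{-1}-2\sqrt{\gamma_n}/\pi$ converges. This proves the first assertion. Item 1 follows from the finite products, since $\sqrt{\gamma_{n+1}}-\sqrt{\gamma_n}\to0$.

For $t<\min\omega$,
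$$(\log P_\omega)'(t)=\lim_{n\to\infty}\Big[\frac2\pi\sqrt{\gamma_n}-\sum_{j\le n}\frac1{y_j-t}\Big].$$
This is increasing in each $y_j$, which gives item 2. Now bound $y_j$ by $\gamma_j\pm C$, compare the sum with an integral, and use (3.1). The derivative is $\sqrt{|t|}+O(1)$ as $t\to-\infty$, which gives item 3. ∎

Fix an admissible $\nu$ and $K\ge1$. For a sequence $y$ as in (2.11), let $\pi^K_{\nu,y}$ be the probability measure on $\mathbb R^K$ proportional to
$$\prod_{i<j}(x_j-x_i)_+^\beta\prod_ih_y(x_i)\,\nu(dx_i),\qquad h_y(t)=\mathbf 1\{t<y_1\}P_y(t)^\beta.$$
The total mass is positive and finite, by admissibility and Lemma 3.1.

**Lemma 3.2.** *If $y\le y'$ coordinatewise, then $\pi^K_{\nu,y}$ is stochastically dominated by $\pi^K_{\nu,y'}$.*

*Proof.* We use the Holley–Preston criterion [KR80, Theorem 2.2]. It gives stochastic domination when the two densities $p,p'$, taken with respect to a $\sigma$-finite product measure on $\mathbb R^K$, satisfy
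$$p(x\wedge x')\,p'(x\vee x')\ge p(x)\,p'(x').$$
This can be checked factor by factor. It holds for $(x_j-x_i)_+^\beta$, which is a log-concave function of the difference. It holds for the pair $h_y,h_{y'}$ by Lemma 3.1(2) and $y_1\le y_1'$. ∎

**Lemma 3.3.** *Under a $\nu$-Gibbs measure, the conditional law of $(x_1,\dots,x_K)$ given $y=(x_{K+j})_{j\ge1}$ is $\pi^K_{\nu,y}$.*

*Proof.* Both laws live on the set of $x\in(\operatorname{supp}\nu)^K$ with $x_1<\dots<x_K<y_1$. By Lemma 3.1(1), both are invariant under resampling one coordinate as in Definition 2.4.

Resample the coordinates in the order $1,\dots,K$, and then in the order $K,\dots,1$. The support of $\nu$ is unbounded below, so the first sweep moves all coordinates below any given level with positive probability. Started from $x'$, the second sweep has a density with respect to $\nu^{\otimes K}$, and this density is positive at every state $z$ with $z_1>x_K'$. The combined kernel thus has an everywhere positive density. Such a kernel has at most one invariant probability measure. ∎

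## 4. Edge universality: proofs of Theorems 2.5 and 2.6

The following consequence of rigidity is proved in Section 6.

**Lemma 4.1.** *Under the hypotheses of Theorem 2.5, the measure $\nu$ is admissible, the laws of $(x_k)$ are tight, and every limit point is $\nu$-Gibbs.*

*Proof of Theorem 2.6.* (i) Let $f$ be a bounded increasing function of finitely many coordinates, $1$-Lipschitz for the supremum norm. For $K$ large, let $q_{K,a}(\nu)$ be its mean under $\pi^K_{\nu,y}$ with the deterministic boundary condition $y_j=\gamma_{K+j}+a$.

Fix $\varepsilon>0$, and let $Q$ be any $\nu$-Gibbs measure. Since $Q$ lives on $\Omega$, the event $\sup_{j>K}|x_j-\gamma_j|\le\varepsilon$ has probability tending to one as $K\to\infty$. Lemmas 3.2 and 3.3 give
$$q_{K,-\varepsilon}(\nu)-o(1)\le Qf\le q_{K,\varepsilon}(\nu)+o(1).$$
Hence
$$0\le Qf-\limsup_Kq_{K,-\varepsilon}(\nu)\le\Delta_\varepsilon(\nu):=\liminf_K\big(q_{K,\varepsilon}(\nu)-q_{K,-\varepsilon}(\nu)\big). \tag{4.1}$$

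By Lemma 3.1(1), $q_{K,a}(\nu)$ is the mean of $f(x_1+a,x_2+a,\dots)$ for the environment $\nu(\cdot+a)$ and the boundary condition $(\gamma_{K+j})_j$. This mean does not change when the environment is multiplied by a constant. Stationarity and the Lipschitz bound therefore imply
$$\mathbb E\big[q_{K,\varepsilon}(\nu)-q_{K,-\varepsilon}(\nu)\big]\le2\varepsilon.$$
The difference is nonnegative by Lemma 3.2, so Fatou's lemma gives $\mathbb E\Delta_\varepsilon\le2\varepsilon$.

Thus $\inf_n\Delta_{1/n}(\nu)=0$ almost surely, on an event that does not depend on $Q$. On this event (4.1) yields
$$Qf=\sup_n\limsup_Kq_{K,-1/n}(\nu).$$
Countably many such $f$ determine $Q$, because their multiples approximate the indicators of upper orthants. This proves uniqueness and measurability.

(ii) The Gaussian $\beta$-ensemble has Lebesgue measure as its environment. It is tame, since (2.9) holds for large $A$ and (2.10) follows from (2.8). By Lemma 4.1, its limit $\mathrm{Airy}_\beta$ is Gibbs for Lebesgue measure. Uniqueness is a case of (i).

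Suppose that $\mathrm{Airy}_\beta$ is also $\nu$-Gibbs. Comparing conditional laws shows that, for almost every configuration, $\nu$ is a positive multiple of Lebesgue measure on each interval $(x_{k-1},x_{k+1})$. Consecutive intervals overlap, and together they cover $\mathbb R$. ∎

*Proof of Theorem 2.5.* Combine Lemma 4.1 with Theorem 2.6(ii). ∎

## 5. Rigidity around the edge: proof of Theorem 2.7

Fix $\theta<\alpha_1<\alpha_2<\theta'$. Constants in this section may depend on these exponents and on $\beta,V,\eta,A$, but not on $T$.

### 5.1. A barrier

**Lemma 5.1.** *For $\alpha\in(0,1/2)$ there is a positive measure $\tau\le\eta\mu_N$ such that $\psi(z)=\int\log|1-z/s|\,\tau(ds)$ is continuous, tends to $+\infty$ at infinity, and satisfies*
$$c(\langle z\rangle\wedge S)^\alpha-C\le\psi(z)\le C\langle z\rangle^\alpha. \tag{5.1}$$

*Proof.* Take $\tau=c_1s^{\alpha-1}\mathbf 1_{[1,S]}\,ds$. By (2.1), $\tau\le\eta\mu_N$ for small $c_1$. Only (5.1) needs an argument. With $t=|z|$, the upper bound follows from $\int_0^\infty\log(1+t/s)s^{\alpha-1}ds=Ct^\alpha$.

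For the lower bound, use $|1-z/s|\ge|1-t/s|$ and
$$\int_0^\infty\log|1-t/s|\,s^{\alpha-1}ds=\frac\pi\alpha\cot(\pi\alpha)\,t^\alpha.$$
The coefficient is positive because $\alpha<1/2$. If $t\le S$, the part of this integral over $s>S$ is nonpositive, and the part over $s<1$ is at most $C\log\langle t\rangle$. For $t\ge S$, the integral over $[1,S]$ increases with $t$. ∎

We write $\tau_1,\psi_1$ and $\tau_2,\psi_2$ for these objects with exponents $\alpha_1$ and $\alpha_2$.

### 5.2. Relocating one particle

For a set $\omega$ of $N-1$ points, put
$$m_\omega=\sup_{\mathbb C}\,(u_\omega-\psi_1).$$
The function $u_\omega-\psi_1$ is upper semicontinuous and tends to $-\infty$ at infinity. It is subharmonic on the connected set $\mathbb C\setminus\operatorname{supp}\mu_N$. Its maximum is therefore attained only on $\operatorname{supp}\mu_N$. Let $y_\omega$ be the smallest maximizer.

**Lemma 5.2.** *The point $y=y_\omega$ is vacant. If $\omega$ is $A$-regular, then*
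$$\int_{J(y)}e^{\beta(u_\omega-\zeta_N)}\,d\nu_\omega\ge c\langle y\rangle^3e^{\beta m_\omega}. \tag{5.2}$$

*Proof.* The function $v=u_\omega-\psi_1-m_\omega$ is nonpositive and vanishes at $y$. By Jensen's formula, its mean on the circle of radius $r$ about $y$ is
$$\sum_{a\in\omega}\log_+\frac r{|a-y|}-\int\log_+\frac r{|s-y|}\,(\mu_N+\tau_1)(ds).$$
This mean is nonpositive, and $\tau_1\le\eta\mu_N$. So (2.6) holds.

Now set $r=A\langle y\rangle^{\theta-1/2}\le A$. Let $g\ge0$ be the Green function of the disc of radius $4r$ about $y$, extended by zero. In this disc the Poisson–Jensen formula reads
$$-v=H+\sum_{a\in\omega}g(\cdot,a)-\int g(\cdot,t)\,(\mu_N+\tau_1)(dt),$$
where $H$ is harmonic, and nonnegative because $v\le0$. Evaluating at $y$ and using (2.1), we get
$$H(y)+\sum_ag(y,a)\le Cr\langle y\rangle^{1/2}\le C\langle y\rangle^\theta.$$

Let $s\in J(y)$. Harnack's inequality gives $H(s)\le3H(y)$, and also $g(s,a)\le3g(y,a)$ when $|a-y|\ge2r$. When $|a-y|<2r$, we have $g(y,a)\ge\log2$, while $g(s,a)\le\log(8r/|s-a|)\le C\log\langle y\rangle$. Consequently
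$$v(s)\ge-C\langle y\rangle^\theta\log\langle y\rangle.$$

We also have $\zeta_N(s)\le C\langle y\rangle^\theta\log\langle y\rangle$. Indeed, if $y\le S/2$, then $s\in[-A,S]$ and $\zeta_N(s)\le C$. If $y>S/2$, we use that $\zeta$ has modulus of continuity $O(t\log(1/t))$ on compact sets, because $V$ is locally Lipschitz and $\varrho$ is bounded. This gives $\zeta_N(s)\le CN^{1/3}r\log N$, which is the claimed bound.

By these two estimates, (5.1) and (2.10), the integral in (5.2) is at least
$$\exp\big(\beta m_\omega+c\langle y\rangle^{\alpha_1}-C\langle y\rangle^\theta\log\langle y\rangle\big).$$
Since $\alpha_1>\theta$, this proves (5.2). ∎

Write $u_k=u_{\omega_k}$ and $m_k=m_{\omega_k}$.

**Lemma 5.3.** *With probability at least $\mathbb P(\mathcal E_A)-Ce^{-T}$, every $k$ satisfies*
$$u_k(x_k)\ge m_k+\tfrac12\zeta_N(x_k)-\beta^{-1}\big(A\langle x_k\rangle^\theta+T\big). \tag{5.3}$$

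*Proof.* Let $B_\omega$ be the set of $s$ such that
$$u_\omega(s)<m_\omega+\tfrac12\zeta_N(s)-\beta^{-1}(A\langle s\rangle^\theta+T).$$
If $\omega$ is $A$-regular, then (2.9) gives $\int_{B_\omega}e^{\beta(u_\omega-\zeta_N)}d\nu_\omega\le e^{\beta m_\omega-T}$. Together with (5.2), this yields
$$K_\omega(B_\omega)\le Ce^{-T}\langle y_\omega\rangle^{-3}K_\omega(J(y_\omega)).$$
Apply (2.4) to both sides. The probability that $\mathcal E_A$ holds and (5.3) fails for some $k$ is at most
$$Ce^{-T}\,\mathbb E\sum_k\langle y_{\omega_k}\rangle^{-3}\,\mathbf 1\{|x_k-y_{\omega_k}|\le A\}.$$

We claim that the last sum is bounded deterministically. Rank the particles by absolute value, and let $n_k$ be the rank of $x_k$. Suppose that $|x_k-y|\le A$, where $y=y_{\omega_k}$. Every particle of smaller rank then lies within $2y+A$ of $y$. As $y$ is vacant, (2.7) gives $n_k\le C\langle y\rangle^{3/2}$. The sum is therefore at most $C\sum_kn_k^{-2}\le C$. ∎

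### 5.3. From the potential to the counting function

The rest of the proof is deterministic, and we assume (5.3). Let $u=u_X$ and $m=\sup_{\mathbb C}(u-2\psi_1)$. As before, this supremum is attained on $\operatorname{supp}\mu_N$. Fix a small absolute constant $\varepsilon_0$, to be chosen at the end.

**Lemma 5.4.** *We have $x_1\ge-CT$. Outside the closed discs of radius $\varepsilon_0/\langle x_k\rangle$ about the particles,*
$$|u(z)-m|\le C(\langle z\rangle^{\alpha_2}+T). \tag{5.4}$$

*Proof.* The upper bound on $u$ follows from $u\le m+2\psi_1$.

From $u_k\le m_k+\psi_1$ and (5.3), we obtain, for $|z-x_k|\le1$,
$$u_k(z)-u_k(x_k)\le C\Lambda_k-\tfrac12\zeta_N(x_k),\qquad\Lambda_k:=\langle x_k\rangle^{\alpha_1}+T. \tag{5.5}$$
Taking $z=x_k$ and using (2.2) gives
$$-CT\le x_k\le C(S+T). \tag{5.6}$$

Next, $u_k(z)=u(z)-\log|z-x_k|\ge u(z)-\log\langle z\rangle-\log\langle x_k\rangle$. On $\operatorname{supp}\mu_N$ we have $\log\langle z\rangle\le\psi_1(z)+C$. Hence $m_k\ge m-\log\langle x_k\rangle-C$, and (5.3) implies
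$$u_k(x_k)\ge m-C\Lambda_k. \tag{5.7}$$

We extend this bound to a small circle. Put $\rho_k=\varepsilon_0/\langle x_k\rangle$. By (2.1), the potential of the restriction of $\mu_N$ to $[x_k-2,x_k+2]$ oscillates by at most $C\langle x_k\rangle^{1/2}\rho_k\log(4/\rho_k)\le C$ on the disc $|z-x_k|\le\rho_k$. The potential of the rest of $\mu_N$ is harmonic there. So on this disc $u_k=\log|F_k|+O(1)$ with $F_k$ holomorphic.

By (5.5), $|F_k|\le e^{C\Lambda_k}|F_k(x_k)|$. The Schwarz lemma then gives $|F_k|\ge|F_k(x_k)|/2$ on the concentric closed disc $\mathbb D_k$ of radius $\rho_ke^{-C\Lambda_k}/4$. Using (5.7), we conclude that
$$u(z)=u_k(z)+\log|z-x_k|\ge m-C\Lambda_k\qquad\text{on }\partial\mathbb D_k.$$
By (5.1), (5.6) and $\alpha_2>\alpha_1$, it follows that $u+\psi_2\ge m-CT$ on every $\partial\mathbb D_k$.

Outside $\bigcup_k\mathbb D_k$, the function $u+\psi_2$ has Laplacian $2\pi(\tau_2-\mu_N)\le0$. It is continuous up to the boundary and tends to $+\infty$ at infinity. The minimum principle gives $u\ge m-CT-\psi_2$ there. ∎

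*Proof of Theorem 2.7.* The function $D$ is bounded and compactly supported. Set
$$\Phi(z)=\int\frac{D(t)}{z-t}\,dt.$$
Integration by parts gives $\operatorname{Re}\Phi=u$. The function $\Phi$ is holomorphic off $[x_1\wedge0,\infty)$ and real on the rest of the real axis. Moreover $\operatorname{Im}\Phi(t+\mathrm ih)=-\pi(p_h*D)(t)$, where $p_h$ is the Poisson kernel.

Given $s\in\mathbb R$, put $\ell=\langle s\rangle^{-1/2}$ and $h=5\varepsilon_0\ell$, and let $|s'-s|\le\ell/2$. Let $R=C(\langle s\rangle+T)$ with $C$ large. We integrate $\Phi'$ along the polygon
$$-R\ \to\ -R+\mathrm iR\ \to\ s'+\mathrm iR\ \to\ s'+\mathrm ih.$$
Around each point of the first two segments, $u$ is harmonic and satisfies (5.4) on a disc of radius $R/4$. Around a point $s'+\mathrm it$ of the last segment, the same is true on a disc of radius $t/2$. Indeed, that disc could meet an excluded disc only if $t\le4\varepsilon_0/\langle s\rangle<h$. The gradient estimate for harmonic functions now gives
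$$|(p_h*D)(s')|\le C(R^{\alpha_2}+T)\log(R/h)\le CT^2\langle s\rangle^{\theta'}. \tag{5.8}$$

It remains to remove the smoothing. Let $B=\sup_t|D(t)|/\langle t\rangle^{\theta'}$, and choose $s$ with $|D(s)|\ge B\langle s\rangle^{\theta'}/2$. Take $I=[s,s+\ell]$ if $D(s)>0$, and $I=[s-\ell,s]$ otherwise. The counting function is monotone and $\mu_N(I)\le C$. Hence $\operatorname{sign}(D(s))\,D\ge|D(s)|-C$ on $I$.

Let $s'$ be the midpoint of $I$. For an absolute constant $C_1$,
$$\int_{I^c}p_h(t-s')\,dt\le C_1\varepsilon_0,\qquad\int_{I^c}p_h(t-s')\langle t\rangle^{\theta'}dt\le C_1\varepsilon_0\langle s\rangle^{\theta'}.$$
Choose $\varepsilon_0$ so that $C_1\varepsilon_0\le1/8$. Then $|(p_h*D)(s')|\ge B\langle s\rangle^{\theta'}/8-C$, and (5.8) gives $B\le CT^2$. Together with Lemmas 5.3 and 5.4, this proves the theorem. ∎

## 6. Gibbs property of the limit: proof of Lemma 4.1

In this section we display the dependence on $N$. Tameness, (2.3) and (2.9) imply that, for some $A$,
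$$\int\exp\big(-A\langle s\rangle^\theta-\beta s_-^{3/2}/3\big)\,\nu(ds)\le1.$$
So $\nu$ is admissible.

### 6.1. Convergence of the particles and the weights

By Theorem 2.7, the variables $B_N=\sup_s|D(s)|/\langle s\rangle^{\theta'}$ and $(x^N_1)_-$ are tight. By (2.1), each $x_k^N$ is then tight too.

Take a subsequence along which $(x^N_k)_k$ converges in law. After passing to a further subsequence and applying Skorokhod's theorem, we may assume that almost surely $\sup_NB_N<\infty$, and that $x_k^N\to x_k$ and $\nu_{\omega_k^N}\to\nu$ for every $k$. The discrepancy bound at $x_k^N$ becomes
$$k-\tfrac2{3\pi}(x_k)_+^{3/2}=O(\langle x_k\rangle^{\theta'}).$$
Therefore
$$x_k-\gamma_k=O(k^{(2\theta'-1)/3})\to0. \tag{6.1}$$

Put $w^N_\omega(t)=\exp\big(u_\omega(t)-u_\omega(\mathrm i)-\zeta_N(t)\big)$. We claim that, for an absolute constant $c_*>0$,
$$w^N_{\omega^N_k}\to c_*P_{\omega_k}\qquad\text{locally uniformly.} \tag{6.2}$$

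Fix a large $n>k$, and define $\gamma_n^N$ by $\mu_N([0,\gamma_n^N])=n$. Consider the signed measure
$$\sum_{j>n}\delta_{x^N_j}-\mu_N|_{(\gamma_n^N,\infty)}.$$
It has total mass zero and, for large $N$, is supported in $[\gamma_n/2,\infty)$. Its distribution function is bounded in absolute value by $|D|$. For bounded $t$, the function $s\mapsto\log(|t-s|/|\mathrm i-s|)$ has derivative $O(s^{-2})$ on that half-line. Integrating by parts, this signed measure contributes $O(B_N\gamma_n^{\theta'-1})$ to $\log w^N_{\omega_k^N}(t)$.

By (2.3), the remaining factors converge as $N\to\infty$ to
$$\prod_{j\le n,\,j\ne k}\frac{|t-x_j|}{|\mathrm i-x_j|}\ \exp\left(-\int_0^{\gamma_n}\log\frac{|t-s|}{|\mathrm i-s|}\,\frac{\sqrt s}\pi\,ds-\frac23t_-^{3/2}\right).$$
At $t=0$ the integral converges as $n\to\infty$. So by (3.1), the exponential is $(c_*+o(1))e^{2\sqrt{\gamma_n}t/\pi}$. Letting $n\to\infty$ proves (6.2).

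### 6.2. Passing the conditional laws to the limit

By (2.4) and (2.5), for each $N$ the quantity
$$\mathbb E\sum_k\int G(\omega_k^N,x_k^N,t)\,w^N_{\omega^N_k}(t)^\beta\,\nu_{\omega^N_k}(dt) \tag{6.3}$$
does not change when the last two arguments of $G\ge0$ are exchanged. We show that the same symmetry holds for the measure $\mathcal M$ on triples $(\omega,s,t)$ defined by
$$\mathcal M(G)=\mathbb E\sum_k\int G(\omega_k,x_k,t)\,P_{\omega_k}(t)^\beta\,\nu(dt).$$

Let $O_{R,n}$ be the open set where $|s|,|t|<R$ and the $n$-th point of $\omega$ exceeds $R$. Take $G$ bounded and continuous, depending on finitely many coordinates, and vanishing outside $O_{R,n}$. Only indices $k\le n$ then contribute to (6.3).

Choose a continuous, compactly supported $\phi\ge\mathbf 1_{[-R,R]}$. Apply the symmetry of (6.3) to $G\chi_N$, where
$$\chi_N(\omega)=\Big(1+\int\phi\,(w_\omega^N)^\beta\,d\nu_\omega\Big)^{-1}.$$
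Each summand is bounded by $\|G\|_\infty$, and converges almost surely by (6.2). Hence $\chi\mathcal M$ is symmetric on $O_{R,n}$, where $\chi(\omega)=(1+\int\phi\,(c_*P_\omega)^\beta d\nu)^{-1}$. The function $\chi$ is positive and depends only on $\omega$, and the sets $O_{R,n}$ exhaust the space. So $\mathcal M$ is symmetric in $s$ and $t$.

By definition, $t\in\operatorname{supp}\nu\setminus\omega$ holds $\mathcal M$-almost everywhere. The same is therefore true of $s$. Since $\int P_{\omega_k}^\beta d\nu>0$, it follows that almost surely the points $x_k$ are distinct and lie in $\operatorname{supp}\nu$. With (6.1), this shows that the limit lies in $\Omega$.

Finally, let $I_k(\omega)$ be the open interval between the $(k-1)$-th and $k$-th points of $\omega$, and let $Z_k(\omega)=\int_{I_k(\omega)}P_\omega^\beta\,d\nu$. Almost surely $0<Z_k(\omega_k)<\infty$. Also, $x_j\in I_k(\omega_j)$ exactly when $j=k$. Given $H\ge0$, apply the symmetry to
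$$G(\omega,s,t)=H(\omega,s)\,\mathbf 1\{s,t\in I_k(\omega),\ Z_k(\omega)>0\}/Z_k(\omega).$$
We obtain
$$\mathbb EH(\omega_k,x_k)=\mathbb E\,\frac1{Z_k(\omega_k)}\int_{I_k(\omega_k)}H(\omega_k,t)\,P_{\omega_k}(t)^\beta\,\nu(dt).$$
This is the $\nu$-Gibbs property. ∎

## 7. Concrete models: proofs of Theorems 2.8 and 2.9

We begin with a simple test for regularity.

**Lemma 7.1.** *Suppose that*
$$\nu_\omega([n,n+1])\le e^{A\langle n\rangle^\theta}\ \ (n\in\mathbb Z),\qquad\nu_\omega\big([y,y+\delta\langle y\rangle^{-1/2}]\big)\ge e^{-A\langle y\rangle^\theta}\ \ (y\in\operatorname{supp}\mu_N). \tag{7.1}$$
*Then $\omega$ is $A'$-regular, with $A'$ depending only on $A$, $\theta$ and $\delta$.*

*Proof.* Summing the first bound gives (2.9) for large $A'$. If $y$ is vacant, then by (2.8) the interval in the second bound lies in $J(y)$ for large $A'$. This gives (2.10). ∎

### 7.1. Deterministic perturbations: proof of Theorem 2.8

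(a) The environment $\nu_N=\exp\big(W_N(b-s/(\kappa N^{2/3}))\big)\,ds$ satisfies (7.1) uniformly in $N$. These measures form a precompact family, and all their limit points have full support. Apply Theorems 2.5 and 2.6(ii) along each subsequence on which $\nu_N$ converges.

(b) Put $d_N=\kappa N^{-1/3}$, and suppose that $\varphi=1$ outside $[-L_0,L_0]$. The environment is
$$\nu_\omega(ds)=\prod_{t\in\omega}\varphi\big((s-t)/d_N\big)\,ds.$$
Its density is bounded by a constant. This is clear if $\varphi\le1$, and otherwise the hard core bounds the number of factors different from $1$. So (2.9) holds for any $\theta>0$.

Choose $a'>a$ and $\eta\in(0,1]$ with $2a'(1+\eta)\|\varrho\|_\infty<1$, and let $y$ be vacant. If $\delta\langle y\rangle^{-1/2}\ge L_0d_N$, then by (2.8) the density equals $1$ on $[y,y+\delta\langle y\rangle^{-1/2}]$, and (2.10) follows.

Otherwise $d_N$ is comparable to $\langle y\rangle^{-1/2}$, because $y\le C_0S$. We claim that, for a large constant $K$, some $s_0$ with $|s_0-y|\le Kd_N$ is at distance at least $a'd_N$ from $\omega$.

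Suppose not. For $a'd_N\le\rho\le Kd_N$, there would then be at least $\rho/(a'd_N)-1$ points of $\omega$ within $\rho$ of $y$. Integrating against $d\rho/\rho$, the left side of (2.6) at $r=Kd_N$ would be at least $K/a'-1-\log(K/a')$. Since $\varrho_N\le\|\varrho\|_\infty/d_N$, the right side is at most $2(1+\eta)K\|\varrho\|_\infty$. This is a contradiction for large $K$.

On the interval of radius $(a'-a)d_N/2$ about $s_0$, every factor in the density is bounded below. By (2.7), only boundedly many factors differ from $1$. This interval thus has mass at least $cd_N$, and it lies in $J(y)$ for large $A$. So (2.10) holds, and the sequence is tame.

By Theorem 2.7, the number of particles in any compact set is tight. The density of $\nu_{\omega_k}$ is bounded, and differs from $1$ only within $L_0d_N$ of a particle. Hence $\nu_{\omega_k}$ converges in probability to Lebesgue measure, and Theorem 2.5 applies.

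(c) We may assume $\varepsilon<1/3$. Normalize the density of $\nu_\omega$ to equal $1$ at $s=0$. Its logarithm is then at most $CN^{-1/3-\varepsilon}|s|$ in absolute value. For $|s|\le C_0S$ this is at most $C\langle s\rangle^\theta$, with $\theta=(1-3\varepsilon)/2$. For $|s|>C_0S$ it is at most $\beta\zeta_N(s)/2$, by (2.2). So (2.9) holds, and (2.10) follows as in Lemma 7.1. The density tends to $1$ locally uniformly, and Theorem 2.5 applies.

For $\varepsilon=0$, take $V=\lambda^2/4$ and
$$F_N=-\log\cosh\Big(N^{1/3}\sum_i\lambda_i\Big).$$
Completing the square shows that the law is the equal mixture of two Gaussian $\beta$-ensembles, translated by $\pm2N^{-2/3}/\beta$. The limit is $\mathrm{Airy}_\beta$ with an independent shift $\pm2/\beta$. This is not a deterministic translate of $\mathrm{Airy}_\beta$, because $\lim_k(x_k-\gamma_k)$ is random. ∎

### 7.2. Quenched disorder: proof of Theorem 2.9

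Let $\nu_N$ be a suitable multiple of the image of $M_N$ in the edge coordinate. It suffices to check the following three properties.

- The bounds (7.1) hold with tight random constants $A_N$.
- The measures $\nu_N$ converge in law to $\nu$, up to a positive factor.
- The measure $\nu$ has full support and is stationary up to normalization.

Indeed, given any subsequence, we can pass to a further one and use Skorokhod's theorem to make $(\nu_N,A_N)$ converge almost surely. Theorem 2.5 then applies to almost every realization. It shows that the laws $\mathbb Q_N$ are tight and that all their limit points are $\nu$-Gibbs. By Theorem 2.6(i), they converge to $\mathrm{Airy}_\beta^\nu$.

The third property is immediate in each case, so we check the first two.

(a) In law, $\nu_N=e^{W(-s/L_N)}ds$ with $L_N=\kappa N^{2/3}\ell_N$. The sum
$$\sum_{n\in\mathbb Z}\langle n\rangle^{-2}\int_n^{n+1}e^{|W(-s/L_N)|}\,ds$$
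has bounded expectation, so it is tight. This gives the upper bound in (7.1). It also gives the lower bound, because $\nu_N(I)\ge|I|^2/\int_Ie^{-W(-s/L_N)}ds$ by the Cauchy–Schwarz inequality.

If $L=0$, the ergodic theorem gives the limit $\mathbb E[e^{W(0)}]\,ds$. By continuity of $W$, the limit is $e^{W(0)}ds$ if $L=\infty$, and $e^{W(-s/L)}ds$ in the remaining case.

(b) By stationarity of increments and scaling, we may take $\nu_N=e^{g_NB_H(s)}ds$ in law, with $g_N\to g$. For $H<\theta<1/2$, we have $\sup_s|B_H(s)|/\langle s\rangle^\theta<\infty$ almost surely. This gives (7.1).

(c) Normalize by $\nu_N([0,1])=1$. The law of $\nu_N$ is then that of $M/M([0,1])$, for every $N$.

Consider the $O(4^p)$ dyadic intervals $I\subset[-2^p,2^p]$ of length at least $2^{-p}$. Each is joined to $[0,1]$ by $O(p)$ steps, where a step passes between an interval and one of its halves. By affine invariance, the logarithms of the mass ratios in all these steps have the same law up to sign. So $\log\nu_N(I)$ has $L^q$ norm $O(p)$ for every $q$.

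Markov's inequality with $q>2/\theta$ and the Borel–Cantelli lemma now give $|\log\nu_N(I)|\le A_N2^{p\theta}$ for all $p$ and all such $I$. Here $A_N$ is almost surely finite, and its law does not depend on $N$. This implies (7.1). ∎

Theorem 1.1 follows from Theorem 2.8 and from Theorem 2.9(a) with $\ell_N=1/N$.
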